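# The blow-up rate for the heat equation with exponential nonlinearity in the plane

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every nonnegative solution of $u_t=\Delta u+e^u$ that blows up at a finite time $T$, in $\mathbb R^2$ or in a smooth bounded planar domain, satisfies $\|u(t)\|_\infty=-\log(T-t)+o(1)$. No symmetry, monotonicity or convexity is assumed. The result extends to nonlinearities without scale invariance, and we find where it stops. For $f(u)=e^{u^p}$, $p\ge1$, blow-up in bounded convex planar domains is always of type I if and only if $p\le2$.

## 1. Introduction

Let $\Omega$ be $\mathbb R^N$ or a smooth bounded domain, and consider
$$u_t=\Delta u+f(u)\ \text{ in }\Omega\times(0,T),\qquad u=0\ \text{ on }\partial\Omega,\qquad 0\le u(\cdot,0)\in L^\infty(\Omega).\tag{1.1}$$
Here $T$ is the maximal existence time. Put
$$M(t)=\|u(t)\|_\infty,\qquad F(u)=\int_u^\infty\frac{d\sigma}{f(\sigma)}.$$
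If $T<\infty$, then $M(t)\to\infty$, and comparison with the ODE gives $F(M(t))\le T-t$. The blow-up is of *type I* if $\liminf_{t\to T}F(M(t))/(T-t)>0$, and of *type II* otherwise.

### Known results

For Sobolev subcritical powers, blow-up is always of type I. This is due to Giga and Kohn [11], with general domains treated in [19, 22]. Souplet [24] extended it to regularly varying nonlinearities.

For exponential growth, including the solid fuel ignition model $f=e^u$, type I blow-up has been proved for special classes of solutions:

- Friedman and McLeod [6] treated solutions with $u_t\ge0$.
- Fila and Pulkkinen [5] treated radial solutions with maximum at the origin, for $f\sim e^u$ and $3\le N\le9$.
- Fujishima and Kan [10] extended the latter result, in the same dimensions, to general nonlinearities such as $e^{u^p}$.

For $f=e^u$ and $N=1$ see Herrero and Velázquez [12].

To my knowledge the planar problem has remained open, even for $e^u$. The recent descriptions of blow-up profiles for $N\le2$ by Ichiya [13], Chabi [4], and Fujishima, Ichiya and Ioku [8] take type I blow-up or time monotonicity as a hypothesis.

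### New results

We assume throughout:

**(F)** $f\in C^1([0,\infty))$ and $f\ge0$. For large $u$, $f=e^\phi$ with $\phi\in C^2$ and $\phi'>0$, and $\phi''/\phi'^2\to0$ as $u\to\infty$.

This is the case $q=1$ of Miyamoto's condition $f'^2/(ff'')\to q$ in [20].

**Theorem 1.** *Assume (F), $T<\infty$, and one of the following.*

*(a) $N=1$.*

*(b) $N=2$ and $\limsup_{u\to\infty}u\phi''(u)/\phi'(u)<1$.*

*(c) $N=2$, $\phi''\ge0$ for large $u$, and $\phi'(u)-2u\to0$. Either $\Omega$ is bounded and convex, or $\Omega=\mathbb R^2$ and $f(0)>0$.*

*Then*
$$\lim_{t\to T}\frac{F(M(t))}{T-t}=1.\tag{1.2}$$

**Theorem 2.** *Assume (F) and $\liminf_{u\to\infty}u\phi''(u)/\phi'(u)>1$. Let $\Omega=B_R\subset\mathbb R^2$ with $R$ sufficiently small. Let $\psi\not\equiv0$ be bounded, nonnegative, radial and nonincreasing. Then for some $\gamma^*>0$ the solution with initial value $\gamma^*\psi$ blows up in finite time, and the blow-up is of type II.*

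For $f=e^{u^p}$ or $ue^{u^p}$, case (b) covers $1\le p<2$, case (c) covers $p=2$, and Theorem 2 covers $p>2$. Theorem 2 also covers $e^{e^u}$. We do not treat $p=2$ in nonconvex domains, and we do not determine the type II rate.

### Method

We use the key idea of [20], which builds on [7, 9]. Under the generalized similarity transformation $F(u)\mapsto\lambda^{-2}F(u)$, all nonlinearities with $q=1$ have the same limit equation, the one with $e^u$. In [20] this transfers intersection properties of radial steady states. Here we apply it to nonradial parabolic solutions, at the parabolic scale and at the smaller scale of a possible bubble.

Comparing the two scales gives a uniform bound on a Gaussian energy (Sections 3–5). A Liouville theorem for the limit equation then gives the rate (Sections 6–7). The energy bound is essential, because the limit equation has the steady state $\log\bigl(8/(1+|x|^2)^2\bigr)$.

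## 2. Preliminaries

If $N=1$ we add a dummy variable and work in $\Omega\times\mathbb R$. We extend $u$ and $u_t$ by zero outside $\Omega$. Since $u\ge0$, the extension satisfies $\Delta u\ge(\Delta u)\mathbf 1_\Omega$ in distributions. By parabolic regularity, $\nabla u$, $D^2u$, $u_t$ and $\nabla u_t$ are bounded in $\Omega$ on compact subintervals of $(0,T)$.

Let $P_\tau$ and $S_\tau$ be the free and Dirichlet heat semigroups. If $a\in\Omega$ stays away from $\partial\Omega$, the maximum principle shows that their kernels satisfy
$$0\le P_\tau(a,x)-S_\tau(a,x)\le Ce^{-c/\tau}\qquad(x\in\Omega).\tag{2.1}$$

### The generalized scaling

Put $h=1/\phi'$ and $G(u)=\int_0^uf$. By (F), $h'\to0$. Hence, for large $u$, $f$ is increasing and convex, and it grows faster than every power. Using $(h/f)'=(h'-1)/f$ and $(hf)'=(h'+1)f$, we get, as $u\to\infty$,
$$h=o(u),\quad F\sim h/f,\quad G\sim hf,\quad (G/f)'\to0,\quad(\log h)'=o(\phi').\tag{2.2}$$
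If $A\to\infty$ and $k\sim h(A)$, then $h(A+kw)\sim h(A)$ locally uniformly in $w\in\mathbb R$. Therefore, locally uniformly,
$$\frac{f(A+kw)}{f(A)}\to e^w,\qquad\frac{G(A+kw)}{kf(A)}\to e^w,\qquad\frac{F(A)}{F(A+kw)}\to e^w.\tag{2.3}$$
Thus the variable $\log(F(A)/F(u))$ of [20] agrees in the limit with $(u-A)/k$. We use this affine form because it preserves the variational structure.

For large $s$ define
$$H(s)=F^{-1}(e^{-s}),\qquad\kappa(s)=H'(s)=e^{-s}f(H(s)).$$
Then
$$\kappa\sim h(H),\qquad\kappa/H\to0,\qquad\kappa'/\kappa=f'(H)F(H)-1\to0.\tag{2.4}$$
We also write
$$\hat f(w)=\frac{f(H+\kappa w)}{f(H)},\qquad\hat G(w)=\frac{G(H+\kappa w)}{\kappa f(H)}.$$

### Two inequalities

Let $\rho=(4\pi)^{-1}e^{-|y|^2/4}$, $\langle\zeta\rangle=\int_{\mathbb R^2}\zeta\rho\,dy$ and $\|\zeta\|^2=\langle|\zeta|^2\rangle$. For Lipschitz $\zeta$, integration by parts gives
$$\begin{aligned}\langle(\tfrac12|y|^2-2)\zeta^2\rangle&=2\langle\zeta\,y\cdot\nabla\zeta\rangle,\\ \langle(\tfrac12|y|^4-4|y|^2)\zeta^2\rangle&=2\langle|y|^2\zeta\,y\cdot\nabla\zeta\rangle.\end{aligned}\tag{2.5}$$
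Subtract the first identity from the second. The resulting weight $\frac12|y|^4-\frac92|y|^2+2$ is at least $c(1+|y|^2)^2$ outside the annulus $\{\frac12<|y|<4\}$. Apply this to $\zeta$ minus its mean over that annulus, and use Poincaré's inequality there. It follows that
$$\|(1+|y|^2)(\zeta-\langle\zeta\rangle)\|\le C\,\||y|\nabla\zeta\|.\tag{2.6}$$

We also use Bandle's mean value inequality [2] (see also [25]). If $V\in C^2(B_r)\cap C(\overline{B_r})$, $-\Delta V\le e^V$ in $B_r\subset\mathbb R^2$, and $\Sigma=\int_{B_r}e^V<8\pi$, then $\pi r^2e^{V(0)}\le\Sigma/(1-\Sigma/8\pi)$. Consequently, whatever the value of $\Sigma$,
$$\int_{B_r}e^V\ge8\pi\,\frac{r^2e^{V(0)}}{8+r^2e^{V(0)}}.\tag{2.7}$$

## 3. A Gaussian energy inequality

Let $T<\infty$. A *slice* is a triple $(a,b,s)$ with $a\in\mathbb R^2$, $b\in[T/2,T]$ and $s$ large. Statements for large $s$ are uniform in $(a,b)$. Put $t=b-e^{-s}$, $x=a+e^{-s/2}y$, $\Omega_s=e^{s/2}(\Omega-a)$, and
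$$U(y)=u(x,t),\qquad w=\frac{U-H}{\kappa},\qquad z=\frac{e^{-s}u_t(x,t)}\kappa.$$
The equation becomes
$$z=\Delta w+\hat f(w)\quad\text{in }\Omega_s.\tag{3.1}$$
Define
$$\Phi=\langle\tfrac12|\nabla U|^2-e^{-s}G(U)\rangle=\kappa^2\langle\tfrac12|\nabla w|^2-\hat G(w)\rangle,$$
$$D=\|z\|^2+\||y|\nabla w\|^2,\qquad Y=\langle|y|^2\hat G(w)\rangle,$$
$$\mu=\langle w\rangle,\qquad m=\langle U\rangle=H+\kappa\mu.$$
A prime on these quantities means $d/ds$ with $(a,b)$ fixed. On bounded intervals of $s$, $\Phi$ is bounded uniformly in $(a,b)$, because $T/4\le t\le T-e^{-s}$.

**Lemma 3.** *There are $c_0,C_0>0$ such that, for large $s$,*
$$\Phi'/\kappa^2\le-\tfrac1{24}D+\tfrac14Y\le C_0-c_0D,\tag{3.2}$$
$$\mu_+^2\le C_0(1+D),\qquad\|\nabla w\|^2\le4\Phi/\kappa^2+C_0(1+D).\tag{3.3}$$
*Moreover, $Y\to0$ along any sequence of slices with $s\to\infty$, $D$ bounded and $\mu\to-\infty$.*

*Proof.* Write $\Phi=\int_\Omega\mathbf e\,\Psi\,dx$, where $\mathbf e=\frac12|\nabla u|^2-G(u)$ and $\Psi=(4\pi)^{-1}e^{-|x-a|^2/4(b-t)}$. Since $u_t=0$ on $\partial\Omega$,
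$$\frac{d\Phi}{dt}=\int_\Omega\bigl(-u_t^2\Psi-u_t\nabla u\cdot\nabla\Psi+\mathbf e\,\Psi_t\bigr)dx.$$
There is no boundary term, so convexity of $\Omega$ plays no role. In the new variables,
$$\Phi'/\kappa^2=-\bigl\langle z^2-\tfrac12z\,y\cdot\nabla w+\tfrac18|y|^2|\nabla w|^2\bigr\rangle+\tfrac14Y.$$
The inequality $\frac12|\alpha\beta|\le\frac34\alpha^2+\frac1{12}\beta^2$ gives the first part of (3.2).

Fix $\delta\in(0,1)$. Choose $L_0$ with $e^{-L_0}<\delta$, and put $L=L_0+2/\delta$. For large $s$, (2.3) gives $\hat G\le\delta$ for $w\le-L_0$, and $\hat G/\hat f\le2$ at $w=-L_0$. By (2.2), $(\hat G/\hat f)'\le\delta$ for $w\ge-L_0$. Hence
$$\hat G(w)\le\delta\,\xi\hat f(w)+\delta,\qquad\xi=(w+L)_+.\tag{3.4}$$
The function $\xi$ vanishes outside $\Omega_s$, since $H/\kappa\to\infty$. Testing (3.1) with $|y|^2\xi\rho$ gives
$$\langle|y|^2\xi\hat f\rangle=\langle|y|^2\xi z\rangle+\||y|\nabla\xi\|^2+\langle(2-\tfrac12|y|^2)\xi\,y\cdot\nabla w\rangle.$$
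Now use $\xi\le(\mu+L)_++|w-\mu|$ and (2.6). With an absolute constant $C$, we get
$$Y\le C\delta\bigl(1+D+(\mu+L)_+^2\bigr).\tag{3.5}$$
Since $\delta$ is arbitrary, the last assertion of the lemma follows.

On $w\ge0$ the function $\hat f$ is convex, and $\hat f'(0)\to1$. Thus $\hat G(w)\ge w_+^2/4$, and (2.6) gives $\mu_+^2\le2Y+CD$. Insert this in (3.5) and fix $\delta$ small. We obtain $Y\le D/12+C$. This proves (3.2) and the bound for $\mu_+$.

Finally take $\delta=\frac14$ and test (3.1) with $\xi\rho$:
$$\langle\xi\hat f\rangle=\langle\xi z\rangle+\|\nabla\xi\|^2-\tfrac12\langle\xi\,y\cdot\nabla w\rangle\le\|\nabla w\|^2+C(1+D).$$
By (3.4), $\langle\hat G\rangle\le\frac14\|\nabla w\|^2+C(1+D)$. This proves the rest of (3.3). ∎

## 4. Slices with large energy and bounded dissipation

In this section we assume (b) or (c). In case (b), fix $\theta\in(0,1)$ such that $u^{-\theta}\phi'(u)$ is nonincreasing for large $u$. In both cases,
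$$\phi'(v)\le2\,\frac vu\,\phi'(u)\qquad\text{for large }u\le v.\tag{4.1}$$

Call a sequence of slices *concentrating* if $s\to\infty$, $D$ is bounded and $\Phi/\kappa^2\to\infty$. We omit the sequence index and pass to subsequences freely. The next lemma is a bubbling analysis in the spirit of Brezis and Merle [3].

**Lemma 4.** *Along a subsequence of any concentrating sequence, $\Gamma=\max_{\overline{B_2}}U$ is attained at points $y_*\to0$, and $(\Gamma-H)/\kappa\to\infty$. Put*
$$\lambda^2=\frac{e^s}{f'(\Gamma)},\qquad\ell=\log\lambda^{-2},\qquad\mathcal M(r)=\int_{B_r(y_*)}e^{-s}f(U)\,dy.$$
*Then $\ell\sim\phi(\Gamma)-\phi(H)\to\infty$, and*
$$\liminf\frac{\mathcal M(R\lambda)}{h(\Gamma)}\ge\frac{8\pi R^2}{8+R^2}\quad\text{for every }R>0,\tag{4.2}$$
$$\Gamma-m\le C\bigl(\kappa+h(\Gamma)+\sqrt{\ell\Phi}\bigr).\tag{4.3}$$
*Moreover, either $m=O(\kappa)$, or $B_3\subset\Omega_s$ and*
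$$\Gamma-m+C\kappa\ge\frac{\mathcal M(r)}{2\pi}\log\frac1r\quad(0<r<1),\qquad\mathcal M(\tfrac12)\le C\kappa\sqrt D.\tag{4.4}$$

*Proof.* **Bounds away from the origin.** By (2.6), $w-\mu$ is bounded in $L^2_{\rm loc}(\mathbb R^2)$ and in $H^1_{\rm loc}(\mathbb R^2\setminus\{0\})$. By (3.3), $\mu\le C$. If $B_3\not\subset\Omega_s$, then $|B_4\setminus\Omega_s|\ge c$ by smoothness of $\Omega$. On that set $w-\mu=-m/\kappa$, so $m=O(\kappa)$.

By (4.1),
$$\hat f(w)\le\exp\bigl(3w_++3(\kappa/H)w_+^2\bigr).$$
Since $\kappa/H\to0$, Trudinger's inequality bounds $\hat f(w)$ in $L^2_{\rm loc}(\mathbb R^2\setminus\{0\})$. Also $-\Delta w\le\hat f(w)+|z|$ in $\mathbb R^2$. The local maximum principle, applied to $w-\mu$, shows that $w$ is bounded above on compact subsets of $\mathbb R^2\setminus\{0\}$.

**Concentration at the origin.** Suppose $w\le C$ in $B_2$ along a subsequence. Then $\Delta w$ is bounded in $L^2(B_2\cap\Omega_s)$. Set $\tilde w=w-\mu$ if $B_3\subset\Omega_s$, and $\tilde w=U/\kappa$ otherwise. In both cases $\tilde w$ is bounded in $L^2(B_2)$ and vanishes on $B_2\cap\partial\Omega_s$. Caccioppoli's inequality then bounds $\int_{B_1}|\nabla w|^2$. As $D$ is bounded, $\Phi/\kappa^2$ is bounded above, a contradiction. Hence $(\Gamma-H)/\kappa\to\infty$ and $y_*\to0$.

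By (2.3), $\phi(\Gamma)-\phi(H)\to\infty$. By (2.2), $e^s\sim f'(H)$ and $\log(h(\Gamma)/h(H))=o(\phi(\Gamma)-\phi(H))$. Thus $\ell\sim\phi(\Gamma)-\phi(H)$ and $\lambda\kappa/h(\Gamma)\to0$.

**The bubble.** Let $W(\eta)=(U(y_*+\lambda\eta)-\Gamma)/h(\Gamma)$. Then $W\le W(0)=0$ in $B_{1/\lambda}$. In the rescaled domain,
$$-\Delta W=\frac{f(\Gamma+h(\Gamma)W)}{f(\Gamma)}-\frac{\lambda^2\kappa}{h(\Gamma)}\,z(y_*+\lambda\eta).$$
In $B_{1/\lambda}$ the first term lies in $[0,1]$, and the second has $L^2$ norm $O(\lambda\kappa/h(\Gamma))=o(1)$.

The mean value inequality for subsolutions now bounds $W$ in $L^1_{\rm loc}(\mathbb R^2)$. Outside the rescaled domain, $W=-\Gamma/h(\Gamma)\to-\infty$, so these domains exhaust $\mathbb R^2$. By elliptic estimates and (2.3), $W$ converges locally uniformly to a solution of $-\Delta W=e^W$ with $W(0)=0$. Applying (2.7) to the limit gives (4.2).

**The remaining estimates.** The mean of $U$ on $\partial B_\lambda(y_*)$ is $\Gamma+O(h(\Gamma))$. By the trace inequality on an annulus, its mean on $\partial B_1(y_*)$ is $m+O(\kappa)$. By Cauchy–Schwarz, the two means differ by at most $C\sqrt\ell\,\|\nabla U\|_{L^2(B_2)}$. With (3.3) this gives (4.3).

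Suppose $B_3\subset\Omega_s$. Green's formula at the centre of $B_1(y_*)$, for $-\Delta U=e^{-s}f(U)-\kappa z$, gives the first part of (4.4). For the second part, test (3.1) with a cutoff supported in $B_2$ and equal to $1$ on $B_1$. ∎

**Lemma 5.** *Consider a concentrating sequence.*

*(i) In case (b), $\liminf\Phi'/\kappa^2\le0$.*

*(ii) In cases (b) and (c), if $\Phi=o(H\kappa)$, then $\liminf\Phi'/\kappa^2<0$.*

*Proof.* We first show that $\mu\to-\infty$, and hence $Y\to0$, provided that
$$h(\Gamma)\bigl(\phi(\Gamma)-\phi(H)\bigr)\ge\beta(\Gamma-H)\quad\text{for a fixed }\beta>\tfrac12.\tag{4.5}$$
This is a sup + inf estimate of the kind proved by Shafrir [23]. If $m=O(\kappa)$, then $\mu=(m-H)/\kappa\to-\infty$. Otherwise use (4.2) and (4.4) with $r=R\lambda$ and $R$ large. They give $\Gamma-m+C\kappa\ge(1+c)(\Gamma-H)$ for some $c>0$. Thus $-\mu\ge c(\Gamma-H)/\kappa-C\to\infty$.

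(i) The left side of (4.5) is at least $\int_H^\Gamma(u/\Gamma)^\theta du\ge(\Gamma-H)/(1+\theta)$. So $Y\to0$, and (3.2) applies.

(ii) By (4.1), $\ell\le C\Gamma^2/(H\kappa)$. Hence (4.3) gives $\Gamma-m\le o(\Gamma)$. Since $m\le H+C\kappa$ and $H\le\Gamma$, we get $m\sim H\sim\Gamma$. In particular (4.4) holds.

By (4.1), $h(\Gamma)\ge\kappa/3$, so (4.2) and (4.4) give $D\ge c>0$. Condition (4.5) holds in case (b) as above. It holds in case (c) because $\phi'(u)\sim2u$ and $\Gamma\sim H$. Thus $Y\to0$, and (3.2) gives the claim. ∎

## 5. The uniform energy bound

Let $\mathcal A=\mathbb R^2$, except in case (c) with $\Omega$ bounded. In that case let $\mathcal A$ be any compact subset of $\Omega$.

**Proposition 6.** *Under the hypotheses of Theorem 1 there is $K$ such that*
$$\Phi\le K\kappa^2\quad\text{for all }a\in\mathcal A,\ b\in[T/2,T]\text{ and large }s.\tag{5.1}$$

*Proof.* In case (a), $w$ does not depend on $y_2$. Hence $D\ge\langle y_2^2|\nabla w|^2\rangle=2\|\nabla w\|^2\ge4\Phi/\kappa^2$. By (3.2) and (2.4),
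$$(\Phi/\kappa^2)'\le C_0-2c_0\Phi/\kappa^2$$
whenever $\Phi\ge0$ and $s$ is large. This proves (5.1).

For (b) and (c) we first prove the following.

**Claim.** *Given $\varepsilon>0$ and a large $s_1$, there is $s_2$ such that no $(a,b)\in\mathcal A\times[T/2,T]$ satisfies*
$$\Phi>\varepsilon H\kappa\quad\text{throughout }[s_1,s_2].\tag{5.2}$$

In proving this we may enlarge $s_1$. Note that $\Phi>\varepsilon H\kappa$ forces $\Phi/\kappa^2\to\infty$ as $s\to\infty$.

**Step 1: the Claim in case (b).** Since $u^\theta h(u)$ is nondecreasing, we have $H\kappa\to\infty$ and
$$\int_{s_1}^{s}\kappa^2\le2\int_{H(s_1)}^{H(s)}h\le C_1(H\kappa)(s),$$
with $C_1$ independent of $s_1$.

For large $s$, the inequality $\Phi>\varepsilon H\kappa$ implies $\Phi'\le\varepsilon\kappa^2/(2C_1)$. Indeed, a sequence of counterexamples has $D$ bounded by (3.2), and so contradicts Lemma 5(i). Thus (5.2) gives
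$$\varepsilon(H\kappa)(s_2)\le C+\tfrac\varepsilon2(H\kappa)(s_2),$$
which is false for large $s_2$.

**Step 2: the Claim in case (c).** Here $\phi(u)=u^2+o(u)$, $H^2\sim s$ and $\kappa^2\sim1/(4s)$. Put $\tilde m(s)=[S_{e^{-s}}u(t)](a)$. Then
$$\tilde m'=e^{-s}[S_{e^{-s}}f(u(t))](a)\ge0,$$
$$m\ge\tilde m\ge[S_{b-T/4}u(T/4)](a)\ge c>0.\tag{5.3}$$
The lower bound is uniform in $(a,b)$. It follows from the strong maximum principle if $\Omega$ is bounded, and from $f(0)>0$ if $\Omega=\mathbb R^2$.

We show that any concentrating sequence with $a\in\mathcal A$ has a subsequence along which
$$\liminf s\tilde m'/\tilde m\ge\tfrac45.\tag{5.4}$$
Since $m\ge c$ and $\kappa\to0$, (4.4) holds. From (2.1), (4.2) and $y_*\to0$ we get $\tilde m'\ge(1-o(1))/\Gamma$. So it suffices to prove
$$m\Gamma\le(\tfrac54+o(1))s.\tag{5.5}$$
If $\Gamma\le\frac54H$, this follows from $m\le H+C\kappa$.

Suppose instead that $\Gamma>\frac54H$. Then $\ell\ge c\Gamma^2$, so $r:=\Gamma\lambda\le e^{-c'\Gamma^2}$. Let $\phi_1\in C^2([0,\infty))$ be convex and equal to $\phi$ for large arguments. Set $V=\phi_1(U)-s+\log\phi'(\Gamma)$. In $B_r(y_*)$ we have $|\phi_1'(U)|\le\phi'(\Gamma)$ and $|f(U)-e^{\phi_1(U)}|\le C$. Hence
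$$-\Delta V\le e^V+g,\qquad g=\phi'(\Gamma)(\kappa|z|+Ce^{-s}),\qquad e^{V(y_*)}=\lambda^{-2}.$$

Solve $-\Delta\chi=g$ in $B_r(y_*)$ with zero boundary values. Since $\|g\|_{L^2(B_r(y_*))}\le C\Gamma$, we have $0\le\chi\le\delta:=C\Gamma r$. The function $V_1=V-\chi+\delta$ satisfies $V\le V_1\le V+\delta$ and $-\Delta V_1\le e^{V_1}$. By (2.7),
$$\mathcal M(r)\ge8\pi h(\Gamma)(1-C\Gamma^{-2})=\frac{4\pi}\Gamma\bigl(1+o(\Gamma^{-1})\bigr).$$
Also $2\log(1/r)=\Gamma^2-s+o(\Gamma)$ and $s\le\Gamma^2$. So (4.4) gives $\Gamma-m\ge\Gamma-s/\Gamma-o(1)$, that is, $m\le s/\Gamma+o(1)$. Since $m\ge c$, this proves (5.5), and hence (5.4).

Put $A=18C_0/c_0$. By (5.4) we can enlarge $s_1$ so that, for $s\ge s_1$,
$$\Phi>\varepsilon H\kappa\ \text{ and }\ D\le A\quad\Longrightarrow\quad\tilde m'\ge\frac3{4s}\tilde m.$$
We may also assume $\frac1{5s}\le\kappa^2\le\frac2{5s}$.

Suppose (5.2) holds, and let $E=\{s\in[s_1,s_2]:D\le A\}$. Integrating (3.2) and using $\Phi(s_2)>0$ gives
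$$\int_{[s_1,s_2]\setminus E}\frac{ds}s\le\tfrac19\log s_2+C,\qquad\text{so}\qquad\int_E\frac{ds}s\ge\tfrac89\log s_2-C.$$
By (5.3), at the time $\max E$ we have $\tilde m\ge cs_2^{2/3}$. At the same time, (3.3) gives $\tilde m\le H+C\kappa\le Cs_2^{1/2}$. This is impossible for large $s_2$, and the Claim is proved.

**Step 3: trapping.** There is $\varepsilon_0>0$ such that, for large $s$,
$$\kappa^2/\varepsilon_0\le\Phi\le\varepsilon_0H\kappa\quad\Longrightarrow\quad\Phi'\le-\varepsilon_0\kappa^2.\tag{5.6}$$
Otherwise, counterexamples with $\varepsilon_0\to0$ and $s\to\infty$ have $D$ bounded by (3.2), and they contradict Lemma 5(ii).

Put $K=1/\varepsilon_0$. Choose $s_1$ so large that, for $s'\ge s\ge s_1$, (5.6) holds and
$$K\kappa^2<\varepsilon_0H\kappa,\qquad|(K\kappa^2)'|\le\tfrac12\varepsilon_0\kappa^2,\qquad(H\kappa)(s')\ge\tfrac13(H\kappa)(s).$$
This is possible by (2.4) and (4.1). The last inequality also gives $\int^\infty\kappa^2ds\ge c\int^\infty dH/H=\infty$.

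By the Claim, each $(a,b)$ has a time in $[s_1,s_2]$ at which $\Phi\le\frac14\varepsilon_0H\kappa$. From then on, as long as $\Phi\ge K\kappa^2$, (5.6) and continuity give $\Phi'\le-\varepsilon_0\kappa^2$ and $\Phi\le\frac34\varepsilon_0H\kappa$. So $\Phi\le K\kappa^2$ is reached before a time independent of $(a,b)$. This inequality then persists, because $\Phi'<(K\kappa^2)'$ whenever $\Phi=K\kappa^2$. ∎

## 6. A Liouville theorem for the limit equation

The second assertion below is an analogue of the theorem of Merle and Zaag [18] for powers. The proof uses the energy and Pohozaev identities of Giga–Kohn type (see [11, 15]) and the auxiliary function of Friedman and McLeod [6].

**Proposition 7.** *Let $0<T_*\le\infty$. Let $v$ be a smooth solution of $v_t=\Delta v+e^v$ in $\mathbb R^2\times(-\infty,T_*)$, bounded above on $\mathbb R^2\times(-\infty,b]$ for each $b<T_*$. Suppose that*
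$$\frac1{4\pi}\int\bigl(\tfrac12|\nabla v|^2-e^v\bigr)(x,t)\,e^{-|x-a|^2/4(b-t)}dx\le K\tag{6.1}$$
*for all $a\in\mathbb R^2$ and $t<b<T_*$. Then $T_*<\infty$. If moreover $e^v\le C/(T_*-t)$, then $v$ does not depend on $x$.*

*Proof.* By (6.1), $\nabla v$ is bounded in $L^2$ on unit discs, uniformly for $t\le b<T_*$. Its components solve $\zeta_t=\Delta\zeta+e^v\zeta$. Interior estimates therefore bound all derivatives of $v$ of positive order on $\mathbb R^2\times(-\infty,b]$. This justifies the integrations below.

By Jensen's inequality, $k(t)=[P_{b-t}v(t)](0)$ satisfies $k'\ge e^k$. As in Kaplan's argument [14], it follows that
$$[P_{b-t}v(t)](0)\le-\log(b-t)\qquad(t<b<T_*).\tag{6.2}$$

**Behaviour in the distant past.** In this proof let $w(y,s)=v(e^{-s/2}y,-e^{-s})-s$ for $s\le0$. Then
$$w_s=\mathcal Lw+e^w-1,\qquad\mathcal L=\Delta-\tfrac12y\cdot\nabla.\tag{6.3}$$
The energy $\mathcal E=\langle\frac12|\nabla w|^2-e^w+w\rangle$ satisfies $\mathcal E'=-\|w_s\|^2$. By (6.1) and (6.2),
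$$\mathcal E(0)\le\mathcal E(s)\le K+\langle w\rangle\le K.$$
So $\langle w\rangle$ is bounded and $\int_{-\infty}^0\|w_s\|^2ds<\infty$.

Let $Q=y\cdot\nabla w+2-\frac12|y|^2$. Integration by parts gives
$$\langle Q\mathcal Lw\rangle=-\tfrac14\||y|\nabla w\|^2+\langle y\cdot\nabla w\rangle,\qquad\langle Qe^w\rangle=0,\qquad\langle Q\rangle=\langle y\cdot\nabla w\rangle.$$
Hence $\frac14\||y|\nabla w\|^2=-\langle Qw_s\rangle$.

Take any $s_n\to-\infty$ with $\|w_s(s_n)\|\to0$. The last identity gives $\||y|\nabla w(s_n)\|\to0$. By (2.6), a subsequence of $w(s_n)$ tends to a constant $c$, in $L^2(\rho)$ and in $H^1$ of an annulus. By Trudinger's inequality, $e^{w(s_n)}\to e^c$ in $L^1$ of the annulus. Then (6.3) forces $c=0$.

Since $\int_s^{s+1}\|w_s\|^2\to0$ as $s\to-\infty$, we conclude that
$$\|w(s)\|\to0\quad\text{as }s\to-\infty.\tag{6.4}$$

**$T_*$ is finite.** If $T_*=\infty$, apply (6.2) with $t=-e^{-s}$ and $b=\frac12e^{-s}$:
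$$\frac1{6\pi}\int w(y,s)e^{-|y|^2/6}dy\le-\log\tfrac32.$$
Since $e^{-|y|^2/6}/\rho\in L^2(\rho)$, the left side tends to $0$ by (6.4). This is a contradiction.

**Independence of $x$.** Assume $e^v\le C/(T_*-t)$, so that $w\le C$. The estimates of the first paragraph, applied at scale $\sqrt{-t}$, bound all spatial derivatives of $w$ of positive order, uniformly for $s\le0$. So $w(s)\to0$ in $C^2_{\rm loc}$ as $s\to-\infty$.

Fix $\varepsilon\in(0,1)$ and let $J=\Delta v+\varepsilon e^v=v_t-(1-\varepsilon)e^v$. Then
$$J_t-\Delta J-e^vJ=(1-\varepsilon)e^v|\nabla v|^2\ge0.$$
The bounded function $j=e^{-s}J=\Delta w+\varepsilon e^w$ thus satisfies $j_s\ge\mathcal Lj+(e^w-1)j$. For its negative part this gives
$$\tfrac12\tfrac d{ds}\|j_-\|^2\le-\|\nabla j_-\|^2+C\|j_-\|^2.$$

For each $R$ there is $s_R$ such that $j_-=0$ in $B_R$ for $s\le s_R$. The first identity in (2.5) then gives $\|\nabla j_-\|^2\ge(\frac{R^2}{16}-\frac12)\|j_-\|^2$. For $R$ large we obtain $\frac d{ds}\|j_-\|^2\le-\|j_-\|^2$ on $(-\infty,s_R]$. As $\|j_-\|$ is bounded, $j_-=0$ there.

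The maximum principle now gives $J\ge0$ for all $t<T_*$. Letting $\varepsilon\to0$, we get $\Delta v\ge0$. A subharmonic function on $\mathbb R^2$ that is bounded above is constant. ∎

## 7. Proof of Theorem 1

Given $t_n\to T$, put $M_n=M(t_n)$, $\tau_n=F(M_n)=e^{-s_n}$ and $\kappa_n=\kappa(s_n)$. Choose $x_n$ with $u(x_n,t_n)\ge M_n-\kappa_n/n$, taking a maximum point if $\Omega$ is bounded. Define
$$v_n(x,t)=\frac{u(x_n+\sqrt{\tau_n}\,x,\ t_n+\tau_nt)-M_n}{\kappa_n}.$$

**Proposition 8.** *Assume (F) and (5.1). Suppose that $\mathcal A=\mathbb R^2$, or that $\Omega$ is bounded and $\mathcal A$ contains a disc of fixed radius about each maximum point of $u(t)$ for $t$ near $T$. Then (1.2) holds. Moreover, for any $t_n\to T$, a subsequence of $v_n(\cdot,0)$ tends to $0$ locally uniformly.*

*Proof.* **Compactness.** Suppose that $(T-t_n)/\tau_n\to T_*\in[1,\infty]$, and that $\sup_xv_n$ is bounded above locally uniformly on $(-\infty,T_*)$. In the rescaled domain, $\partial_tv_n=\Delta v_n+\hat f(v_n)$, where $\hat f$ and $\hat G$ are taken at $s_n$. For $a\in\mathbb R^2$ and $t<b<T_*$, (5.1) gives
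$$\frac1{4\pi}\int\bigl(\tfrac12|\nabla v_n|^2-\hat G(v_n)\bigr)e^{-|x-a|^2/4(b-t)}dx\le K\,\frac{\kappa(s_n-\log(b-t))^2}{\kappa(s_n)^2}.\tag{7.1}$$
The right side tends to $K$ by (2.4). Hence $\nabla v_n(t)$ is bounded in $L^2_{\rm loc}$, locally uniformly in $t$.

Duhamel's formula and $S_\tau\le P_\tau$ give $v_n(0,0)\le[P_1v_n(-1)](0)+C$. So $v_n(-1)$ is bounded in $L^1_{\rm loc}$. Outside the rescaled domain $v_n=-M_n/\kappa_n\to-\infty$, so these domains exhaust $\mathbb R^2$.

For each test function $\eta$, the equation shows that $\frac d{dt}\int v_n\eta$ is locally bounded. With Poincaré's inequality, this bounds $v_n$ in $L^\infty_{\rm loc}(L^2_{\rm loc})$. By parabolic estimates and (2.3), a subsequence converges locally uniformly, together with its gradient, to a solution $v$ of $v_t=\Delta v+e^v$ with $v(0,0)=0$. Fatou's lemma and dominated convergence turn (7.1) into (6.1).

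**The blow-up is of type I.** Suppose not. Fix $t_0$ near $T$ and let $T_n\uparrow T$. Let $t_n$ maximize $(T_n-t)/F(M(t))$ on $[t_0,T_n]$. The maximum $A_n$ tends to infinity, so $t_n\to T$ and $T_*=\infty$. By maximality,
$$\frac{F(M_n)}{F(M(t_n+\tau_nt))}\le\frac{A_n}{A_n-t}\to1$$
locally uniformly in $t\in\mathbb R$. By (2.3), $\sup_xv_n\le o(1)$. The limit $v\le0$ is defined for all times and satisfies (6.1). This contradicts Proposition 7.

**The constant is 1.** Now take any $t_n\to T$. Along a subsequence, $(T-t_n)/\tau_n\to T_*\in[1,\infty)$. The type I bound and (2.3) give the upper bound needed for compactness, and the limit satisfies $e^v\le C/(T_*-t)$.

By Proposition 7, $v$ does not depend on $x$. Since $v(0,0)=0$, we have $v=-\log(1-t)$. This solution must exist for all $t<T_*$, so $T_*=1$. ∎

Propositions 6 and 8 prove Theorem 1, once we check that in a bounded convex domain the maximum points stay away from $\partial\Omega$. This is the moving plane argument of [6], which we recall.

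For a unit vector $e$, put $d_e(x)=\max_{x'\in\overline\Omega}(x'-x)\cdot e$. By Hopf's lemma and compactness, there is $\delta>0$ such that $\partial_eu(x,T/2)<0$ for all $e$ and all $x\in\overline\Omega$ with $d_e(x)\le2\delta$. So for $\delta'\le\delta$, the reflection of the cap $\Omega\cap\{d_e<\delta'\}$ across $\{d_e=\delta'\}$ lies in $\Omega$, and $u(\cdot,T/2)$ is larger at the reflected points.

The maximum principle preserves this ordering. Hopf's lemma then gives $\partial_eu<0$ in $\Omega\cap\{d_e\le\delta\}$ for $t\ge T/2$. By convexity, $\operatorname{dist}(x,\partial\Omega)=\min_ed_e(x)$. Hence no maximum point lies within distance $\delta$ of $\partial\Omega$, and Theorem 1 is proved. ∎

## 8. Proof of Theorem 2

By hypothesis, for large $u$ we have $\phi''>0$ and $(u\phi')'\ge p_1\phi'$ with some $p_1>2$. Hence there is $p>2$ with $u\phi'(u)\ge p\phi(u)$ for large $u$. Fix $\beta\in(2/p,1)$.

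We first show that a small disc carries no large almost stationary state. The function $\mathcal P$ in the proof is due to Atkinson and Peletier [1].

**Lemma 9.** *Let $R$ be sufficiently small. Let $u\in C^2(\overline{B_R})$ be radial and nonincreasing, with $u=0$ on $\partial B_R$. If $\|\Delta u+f(u)\|_{L^2(B_R)}\le1$, then $u(0)<1$.*

*Proof.* Write $|x|=2e^{-\sigma/2}$, $R=2e^{-\sigma_0/2}$ and $\omega(\sigma)=u(x)$. Then
$$\omega''+e^{-\sigma}f(\omega)=k,\qquad\int_{\sigma_0}^\infty e^\sigma k^2d\sigma\le1,$$
with $\omega(\sigma_0)=0$, $\omega'\ge0$, and $\omega'=O(e^{-\sigma})$ at infinity. Below, $o(1)$ refers to $\sigma_0\to\infty$ and is uniform in $u$.

By Cauchy–Schwarz, $\int_\sigma^\infty|k|\le e^{-\sigma/2}$ and $\int_{\sigma_0}^\infty(\sigma-\sigma_0)|k|=o(1)$. Taylor's formula therefore gives
$$\omega(\sigma)=(\sigma-\sigma_0)\omega'(\sigma)+\int_{\sigma_0}^\sigma(\tau-\sigma_0)e^{-\tau}f(\omega(\tau))\,d\tau+o(1).\tag{8.1}$$
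If $f(\omega(\sigma))<e^{\beta\sigma}$ for all $\sigma$, then letting $\sigma\to\infty$ gives $u(0)=o(1)$, and we are done.

Otherwise let $\sigma_1>\sigma_0$ be the first point of equality. Put $\omega_1=\omega(\sigma_1)$ and $\alpha=\omega'(\sigma_1)$. Then $\omega_1\to\infty$ and $\phi(\omega_1)=\beta\sigma_1$. By (8.1), $\omega_1\le\sigma_1\alpha+o(1)$. Hence, for a fixed $c>0$,
$$\alpha\ge1/\sigma_1,\qquad\alpha\phi'(\omega_1)\ge p\beta-o(1)\ge2+2c.\tag{8.2}$$

We need two rough bounds on $[\sigma_1,\infty)$. First, $\omega'\le\alpha+e^{-\sigma_1/2}\le2\alpha$. Second, for $\sigma\ge\sigma_1+1$, integrate the equation over $(\sigma,\infty)$ and use (8.1):
$$e^{-\sigma}f(\omega(\sigma))\le\omega'(\sigma)+1\le\omega(\sigma)+2\le f(\omega(\sigma))^{1/2}.$$
By monotonicity, $\phi(\omega(\sigma))\le2\sigma+2$ for all $\sigma\ge\sigma_1$. Since $\log\phi'=o(\phi)$ by (2.2), we get $\phi'(\omega)\le e^{\sigma/4}$ there.

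Now let $\mathcal P=\omega'-\frac12\phi'(\omega)\omega'^2-e^{-\sigma}f(\omega)$. On $[\sigma_1,\infty)$,
$$\mathcal P'=k\bigl(1-\phi'(\omega)\omega'\bigr)-\tfrac12\phi''(\omega)\omega'^3\le|k|(1+2\alpha e^{\sigma/4}).$$
We have $\mathcal P(\infty)=0$, and $\mathcal P(\sigma_1)\le-c\alpha$ by (8.2). Integrating gives
$$c\alpha\le e^{-\sigma_1/2}+C\alpha e^{-\sigma_1/4}.$$
For large $\sigma_0$ this contradicts $\alpha\ge1/\sigma_1$. ∎

Fix $R$ so small that Lemma 9 applies and $4/R^2\ge\max_{[0,2]}f$. Then $2-|x|^2/R^2$ is a supersolution, so initial values bounded by $1$ give global solutions.

Let $u^\gamma$ be the solution with initial value $\gamma\psi$. It is radial and nonincreasing in $|x|$. Following Ni, Sacks and Tavantzis [21], consider
$$I=\{\gamma>0:\ u^\gamma\text{ is global}\}.$$
By comparison, $I$ is an interval containing all small $\gamma$.

**$I$ is open.** Let $u=u^\gamma$ be global, and suppose that $\|u_t\|_{L^2}>1$ for all $t>0$. Then the energy $E(t)=\int(\frac12|\nabla u|^2-G(u))$ tends to $-\infty$. By (2.2), $uf(u)-2G(u)\ge u^4-C$. So for large $t$,
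$$\tfrac12\tfrac d{dt}\int u^2=-2E+\int(uf(u)-2G(u))\ge1+c\Bigl(\int u^2\Bigr)^2.$$
This forces finite-time blow-up, as in Levine's argument [16], which is a contradiction.

Hence $\|u_t\|_{L^2}\le1$ at some time, and Lemma 9 gives $\|u\|_\infty<1$ at that time. By continuous dependence, all nearby $\gamma$ belong to $I$.

**$I$ is bounded.** For a large $u_1$, let $f_0=(f-f(u_1))\mathbf 1_{[u_1,\infty)}$. It is convex, $f_0(0)=0$ and $f_0\le f$. The function $F_0(u)=\int_u^\infty1/f_0\in(0,\infty]$ satisfies $F_0\sim F$ at infinity. As in (6.2), Jensen's inequality shows that every global solution satisfies
$$F_0\bigl([S_\tau u(t)](0)\bigr)\ge\tau\qquad(t\ge0,\ \tau>0).\tag{8.3}$$
For large $\gamma$ this fails at $t=0$, $\tau=1$.

Therefore $I=(0,\gamma^*)$, and $u=u^{\gamma^*}$ blows up at some $T<\infty$. Letting $\gamma\uparrow\gamma^*$, we see that $u$ still satisfies (8.3) for all $t<T$ and all $\tau>0$.

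**The blow-up is of type II.** We show that type I blow-up is incompatible with (8.3). Matano and Merle [17] used a related idea for powers in high dimensions.

Suppose the blow-up is of type I, and write $\sigma(t)=-\log(T-t)$. By (2.4), $\|f(u(t))\|_\infty\le C\kappa(\sigma(t))/(T-t)$ for $t\ge t_0$, with $t_0$ near $T$. Also $e^{s/4}\kappa(s)$ increases to infinity for large $s$. Duhamel's formula and the estimate $\|\nabla S_\tau g\|_\infty\le C\tau^{-1/2}\|g\|_\infty$ give
$$\|\nabla u(t)\|_\infty\le C+\frac{C\kappa(\sigma(t))}{(T-t)^{1/4}}\int_{t_0}^t\frac{dt'}{(t-t')^{1/2}(T-t')^{3/4}}\le\frac{C\kappa(\sigma(t))}{\sqrt{T-t}}.\tag{8.4}$$
On any slice we have $\sigma(t)\le s$. So, for large $s$,
$$\Phi\le\tfrac12e^{-s}\|\nabla u(t)\|_\infty^2\le C\kappa(s)^2.$$
Thus (5.1) holds with $\mathcal A=\mathbb R^2$.

Apply Proposition 8 with $x_n=0$. We get $t_n\to T$ with $\tau_n\sim T-t_n$ and $v_n(\cdot,0)\to0$ locally uniformly. By (8.4) these functions are uniformly Lipschitz, so $[P_2v_n(\cdot,0)](0)\to0$.

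Since $\kappa_n=\tau_nf(M_n)\ge\tau_nM_n$, we have $M_ne^{-c/\tau_n}=o(\kappa_n)$. With (2.1) this gives
$$[S_{2\tau_n}u(t_n)](0)=M_n+o(\kappa_n).$$
By (2.3), $F_0\bigl([S_{2\tau_n}u(t_n)](0)\bigr)\sim F(M_n)=\tau_n$. But (8.3) says that this quantity is at least $2\tau_n$. This contradiction proves Theorem 2. ∎
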